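# Game logic has no finite axiomatization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We refute Parikh's conjecture that his calculus for game logic is complete. More strongly, no finite set of axiom schemes and schematic rules axiomatizes game logic. The same construction shows that cut cannot be eliminated from Kozen's calculus for the modal μ-calculus, and that the Kozen–Park axioms are incomplete for some flat modal fixpoint logic.

## 1. Introduction

Chen, Greco, Palmigiano and Tzimoulis [6] ask for well-behaved calculi for non-normal modal logics. They construct such calculi for monotone modal logic and some of its fixpoint-free extensions, and the display method has since been extended to all inductive axioms [7]. One of their motivating examples is Parikh's game logic, which adds iteration to monotone modal logic. Its most basic proof-theoretic question has been open for forty years.

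### Previously known results

* Parikh [14] proposed a Hilbert calculus **Par** and conjectured that it is complete. Completeness is known for the dual-free and the iteration-free fragments [14, 15].
* A proof of the conjecture was published in [8]. It relies on the completeness of a cyclic system from [3], which Kloibhofer [10] refuted, reopening the problem. Abou El Wafa and Platzer [1] obtained a complete calculus by adding a further family of axioms, and left open whether these are needed.
* Kozen's axiomatization [11] is complete for the modal μ-calculus [18], and its monotone version is complete for the monotone μ-calculus [9]. Whether Kozen's system is complete without cut is described as a major open problem in [2]. The question is also open for the variant with strengthened induction [3, 10].
* For flat fixpoint logics, the Kozen–Park axioms are complete under syntactic restrictions [16, 17]. The general completeness theorem of [16] uses additional axioms and rules.

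### New results

Section 3 defines explicit valid formulas $\theta_k$, for $k\ge3$. Each is built from a single least fixpoint, and can be read as a formula of game logic or of the μ-calculus.

**Theorem 1.** Par is incomplete. It does not prove $\theta_3$, even if the atomic games are axiomatized as normal modalities. Par is also incomplete for formulas with just one atomic game.

A *rule* is a finite list of game logic formulas $\varphi_1,\dots,\varphi_n/\chi$, where $n=0$ gives an axiom scheme. Its *instances* are obtained by substituting formulas for proposition letters and games for atomic games. Par can be presented by finitely many rules.

**Theorem 2.** No finite set of rules derives exactly the valid formulas of game logic.

Theorem 2 includes rules that merely preserve validity. It does not exclude calculi with side conditions, extra connectives or cyclic proofs.

**Theorem 3.** In the polymodal μ-calculus over Kripke models:

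1. The valid formula $\theta_3$ has no cut-free proof in Kozen's sequent calculus, even with the strengthened induction rule.
2. For every $r\ge1$, each proof of the one-variable formula $\theta_{2r+1}$ in Kozen's system contains a formula with more than $r$ fixpoint variables.
3. The Kozen–Park system $\mathbf K_\sharp(\Gamma)$ of [16] is incomplete for some $\Gamma$ consisting of one formula.

All three theorems rest on one construction. It is a general Kripke frame in which all fixpoints with few variables exist among the admissible sets, but $\theta_k$ fails. The proofs of Theorems 1 and 3 are self-contained. Theorem 2 uses two published results, stated in Section 6.

Refuting induction principles in a nonstandard model follows Berardi and Tatsuta's work in first-order logic [4]. The design of $\theta_k$ was suggested by the splitting traces in [10]. The counting in Section 4 resembles the rectangle arguments of communication complexity. Theorem 3(2) is an analogue for proofs of the variable hierarchy for expressiveness [5].

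## 2. Preliminaries

### Game logic

Formulas and games are given by
$$\varphi::=p\mid\bot\mid\neg\varphi\mid\varphi\vee\varphi\mid\langle\gamma\rangle\varphi,\qquad
\gamma::=g\mid\varphi?\mid\gamma;\gamma\mid\gamma\sqcup\gamma\mid\gamma^d\mid\gamma^*.$$
A *model* is a nonempty set $W$ with a valuation and a monotone map $g:\mathcal P(W)\to\mathcal P(W)$ for each atomic game. We identify expressions with their values. Thus $\langle\gamma\rangle\varphi=\gamma(\varphi)$, where
$$\varphi?(A)=\varphi\wedge A,\qquad(\gamma;\delta)(A)=\gamma(\delta(A)),\qquad(\gamma\sqcup\delta)(A)=\gamma(A)\vee\delta(A),$$
$$\gamma^d(A)=\neg\gamma(\neg A),\qquad\gamma^*(A)=\mu y.\,A\vee\gamma(y).$$
A formula is *valid* if it is true everywhere in every model. Kripke models are the special case in which each $g$ is a relational diamond.

The axioms of Par are the tautologies and
$$\langle\psi?\rangle\varphi\leftrightarrow\psi\wedge\varphi,\qquad
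\langle\gamma;\delta\rangle\varphi\leftrightarrow\langle\gamma\rangle\langle\delta\rangle\varphi,\qquad
\langle\gamma\sqcup\delta\rangle\varphi\leftrightarrow\langle\gamma\rangle\varphi\vee\langle\delta\rangle\varphi,$$
$$\langle\gamma^d\rangle\varphi\leftrightarrow\neg\langle\gamma\rangle\neg\varphi,\qquad
\langle\gamma^*\rangle\varphi\leftrightarrow\varphi\vee\langle\gamma\rangle\langle\gamma^*\rangle\varphi.$$
Its rules are modus ponens and
$$\frac{\varphi\to\psi}{\langle\gamma\rangle\varphi\to\langle\gamma\rangle\psi},\qquad
\frac{\langle\gamma\rangle\varphi\to\varphi}{\langle\gamma^*\rangle\varphi\to\varphi}.$$

### Algebras and narrow terms

An *algebra* is a Boolean algebra $B$ with a family of monotone maps $g:B\to B$. Its *terms* are
$$t::=x\mid A\mid t\vee t\mid t\wedge t\mid g(t)\mid g^d(t)\mid\mu x.t\mid\nu x.t\qquad(A\in B).$$
Here $\mu x.t$ denotes the least prefixed point in $B$, that is, the least $A$ with $t(A)\le A$, if it exists. Dually, $\nu x.t$ denotes the greatest postfixed point.

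A term is *total* if all its subterms have values under all assignments. Total terms are monotone in every variable, so these extremal points are fixed points. The dual term $t^d$ swaps $\vee$ with $\wedge$, $g$ with $g^d$, and $\mu$ with $\nu$, and complements the constants. It is total exactly when $t$ is, and then $t^d(\vec x)=\neg t(\neg\vec x)$.

**Definition.** Let $r\ge1$. A term is *$r$-narrow* if every operand of $\vee$, $\wedge$, $g$ or $g^d$ in it has at most $r$ free variables. An algebra is *$r$-closed* if all its $r$-narrow terms are total.

Given a valuation, we read a μ-calculus formula as a term by taking its negation normal form and treating literals as constants. A formula with at most $r$ fixpoint variables is $r$-narrow.

**Lemma 4.** Fix an $r$-closed algebra on $B$ and a valuation in $B$.

(a) Every game logic formula has a value in $B$. Every game denotes a map defined by a 1-narrow term $t(x)$. All theorems of Par have value $\top$.

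(b) For any games $\gamma_1,\dots,\gamma_m$, the algebra $(B;\gamma_1,\dots,\gamma_m)$ is $r$-closed.

*Proof.* Suppose that $s(x)$ is 1-narrow with no free variable other than $x$, and that $t$ is $q$-narrow with at most $q$ free variables. Then $s(t)$ is $q$-narrow. Indeed, an operand of $s$ in which $x$ is free has no other free variable, so after substitution it has just the free variables of $t$.

For (a), use simultaneous induction on formulas and games. Atomic games and the five game constructors give the terms
$$g(x),\quad A\wedge x,\quad s(t(x)),\quad s(x)\vee t(x),\quad s^d(x),\quad\mu y.(x\vee s(y)).$$
These are 1-narrow, hence total. The axioms and rules of Par then hold by monotonicity and the definition of a least prefixed point.

For (b), replace each $\gamma_i$ and $\gamma_i^d$ in an $r$-narrow term by its defining term. By the first paragraph, every subterm becomes an $r$-narrow term of the original algebra, which is total. ∎

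## 3. A valid formula

Fix $k\ge3$. The indices $i,j,l$ range over $\{1,\dots,k\}$. Take atomic games $b_i$ and $c_{ij}$, and define
$$\begin{aligned}
Y_i(x)&=x\wedge b_i(x),\\
\Omega_i(x)&=\bigvee_j c_{ij}(Y_j(x)),\qquad\qquad \Psi(x)=\bigwedge_i\Omega_i(x),\\
\Sigma_i(x)&=\bigwedge_j c_{ij}^d(\Omega_j(x))\ \wedge\ \bigwedge_{l\ne i}b_l^d(\Psi(x)),\\
F(x)&=\bigvee_i\Sigma_i(x).
\end{aligned}$$
Put
$$X=\mu x.F(x),\qquad\theta_k=\neg\bigl(X\wedge\Psi(X)\bigr).$$

Each of the unary terms above is a game. Read $x$ as $\top?$, application as composition, $\vee$ as $\sqcup$, and $\wedge$ as the dual of $\sqcup$. Then $X=\langle F^*\rangle\bot$, so $\theta_k$ is a formula of game logic.

**Proposition 5.** $\theta_k$ is valid.

*Proof.* Every monotone map $g$ satisfies
$$A\cap A'=\varnothing\ \Longrightarrow\ g(A)\cap g^d(A')=\varnothing.\tag{D}$$
In any model, the sets $Z_\alpha=\bigcup_{\beta<\alpha}F(Z_\beta)$ increase with the ordinal $\alpha$ and eventually equal $X$. We prove by induction on $\alpha$ that
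$$\Sigma_i(Z_\alpha)\cap\Omega_i(Z_\alpha)=\varnothing\quad\text{for all }i.\tag{1}$$

Put $U_i=\bigcup_{\beta<\alpha}\Sigma_i(Z_\beta)$, so that $Z_\alpha=\bigcup_iU_i$. Below, $\beta$ ranges over the ordinals less than $\alpha$. The induction hypothesis and monotonicity give
$$U_i\cap\Omega_i(Z_\beta)=\varnothing.\tag{2}$$
Hence $Z_\alpha\cap\Psi(Z_\beta)=\varnothing$. By (D), $b_i(Z_\alpha)$ is then disjoint from $\Sigma_l(Z_\beta)$ whenever $l\ne i$. Therefore
$$Y_i(Z_\alpha)\subseteq U_i.\tag{3}$$

By (2) and (3), $Y_j(Z_\alpha)\cap\Omega_j(Z_\beta)=\varnothing$ for all $j$. Applying (D) to each $c_{ij}$ gives $\Omega_i(Z_\alpha)\cap\Sigma_i(Z_\beta)=\varnothing$. So $\Omega_i(Z_\alpha)\cap U_i=\varnothing$ for all $i$.

By (3) again, $Y_j(Z_\alpha)\cap\Omega_j(Z_\alpha)=\varnothing$ for all $j$. Applying (D) to each $c_{ij}$ once more gives (1).

Finally, $X=\bigcup_i\Sigma_i(X)$, and $\Psi(X)\subseteq\Omega_i(X)$ for all $i$. So (1) gives $X\cap\Psi(X)=\varnothing$. ∎

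The invariant (1) has $k$ components. In the frame we now build, each fixpoint variable can carry only one of them.

## 4. The countermodel

### 4.1 The frame

There are finitely many *types*: $y_i$, $w_{ij}$ and $z$. Let $S$ contain one point $u^n$ for each type $u$ and each $n\in\mathbb N$. Let $W=S\cup\{\infty\}$. Each atomic game is interpreted as the diamond of a relation on $W$, as follows.

| point | atomic game | successors |
|---|---|---|
| $y_i^n$ | $b_i$ | $y_i^n,\ \infty$ |
| $y_i^n$ | $b_l$, for $l\ne i$ | $z^{n-1}$ |
| $y_i^n$ | $c_{ij}$, for each $j$ | $w_{j1}^{n-1},\dots,w_{jk}^{n-1}$ |
| $w_{ij}^n$ | $c_{ij}$ | $y_j^n,\ \infty$ |
| $z^n$ | $c_{ij}$, for each $i,j$ | $y_j^n,\ \infty$ |

For $n=0$, the successor sets in the second and third rows are empty. For every combination of point and atomic game not listed, the only successor is $\infty$.

Call a subset of $W$ *small* if it is a finite subset of $S$, and *large* if its complement is small. Let $B_k$ be the Boolean algebra of all small and large sets.

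Each point of $S$ has finitely many predecessors, all in $S$. Only the points $y_i^0$ can lack successors. Hence every diamond $a$ and every box $a^d$ maps small sets to small sets. By duality they map large sets to large sets. We obtain an algebra $\mathbb A_k$ on $B_k$ whose operators are normal.

**Lemma 6.** Every prefixed point of $F$ in $B_k$ is large. So if $X$ has a value in $\mathbb A_k$, then $\theta_k$ is false at $\infty$.

*Proof.* Let $F(Z)\subseteq Z$. We show by induction on $n$ that $y_i^n\in Z$ for all $i$. For $n=0$, we have $y_i^0\in\Sigma_i(Z)$ vacuously.

Suppose all $y_j^n$ lie in $Z$. Then $y_j^n\in Y_j(Z)$, by the first row of the table. So $w_{ij}^n\in\Omega_i(Z)$ for all $i,j$, and $z^n\in\Psi(Z)$. It follows that $y_i^{n+1}\in\Sigma_i(Z)\subseteq Z$.

Thus $Z$ is infinite, hence large. If $X$ exists, then $X$ and $\Psi(X)$ are both large, so both contain $\infty$. ∎

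The rest of this section proves the following.

**Theorem 7.** If $k>2r$, then $\mathbb A_k$ is $r$-closed.

### 4.2 Leaves

We regard total terms as monotone functions of the assignment. To each total term $t$ we attach a finite set $L(t)$ of *leaves*. A leaf is an expression $o(f)$, where $o$ is $a$ or $a^d$ for an atomic game $a$, and the *argument* $f$ is a monotone function of the assignment. Define:

* $L(x)=L(A)=\varnothing$;
* $L(s\vee s')=L(s\wedge s')=L(s)\cup L(s')$;
* $L(o(s))=L(s)\cup\{o(s)\}$;
* $L(t)=\{o(f[t/x]):o(f)\in L(s)\}$ if $t$ is $\mu x.s$ or $\nu x.s$.

Here $f[t/x]$ evaluates $f$ after resetting $x$ to the value of $t$.

A *polynomial* is an expression built with $\vee$, $\wedge$ and constants. The next lemma is a form of the standard guarded transformation.

**Lemma 8.** A total term $t$, and the argument of each of its leaves, are equal to polynomials in the free variables and the leaves of $t$.

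*Proof.* Use induction on $t$. Only the fixpoint cases need an argument, and they are dual to each other.

Let $t=\mu x.s$. By the induction hypothesis and distributivity,
$$s=f_0\vee(x\wedge f_1),\tag{4}$$
where $f_0,f_1$ are polynomials in the leaves of $s$ and its free variables other than $x$. The leaves may still depend on $x$.

Since $x\wedge f_1\le x$, the functions $s$ and $f_0$ have the same prefixed points in $x$. So $t$ is the least prefixed point of $f_0$, and $t=f_0[t/x]$. This expresses $t$ in the required form. For the arguments of the leaves, substitute $t$ for $x$ in the polynomials given by the induction hypothesis, and use this expression for $t$. ∎

### 4.3 Brackets

A *bracket* $P$ is a pair of sequences in $B_k$ with
$$A_0\subseteq A_1\subseteq\cdots\subseteq A'_1\subseteq A'_0.$$
Define two sets of types:

* $P^+$ consists of the types with infinitely many points in $\bigcup_pA_p$;
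* $P^-$ consists of the types with infinitely many points outside $\bigcap_pA'_p$.

We say that $P$ *separates $u$ from $v$* if $(u,v)$ or $(v,u)$ belongs to $P^+\times P^-$. The case $u=v$ is allowed.

Monotone functions act on brackets termwise. So if $\rho$ assigns brackets to variables, then each total term, leaf or leaf argument $f$ yields a bracket $f(\rho)$. This action commutes with substitution.

A constant bracket, with all sets equal to one $A\in B_k$, separates nothing, because $A$ is small or large. Moreover,
$$(P\vee Q)^+=P^+\cup Q^+,\qquad(P\vee Q)^-\subseteq P^-\cap Q^-,$$
and dually for $\wedge$. Consequently:

**(Poly)** Any pair of types separated by a polynomial in some brackets is separated by one of those brackets.

**Lemma 9.** Let $Q$ be a bracket, and let $o$ be $a$ or $a^d$.

(a) If $o(Q)$ separates $w_{ij}$ from $v$, then $a=c_{ij}$ and $v=y_i$. Moreover, $Q$ separates $y_j$ from each of $w_{j1},\dots,w_{jk}$.

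(b) If $o(Q)$ separates $z$ from some type, then $a$ is one of the $c_{ij}$.

(c) Suppose $o(Q)$ separates some pair. Then either $a$ is some $c_{ij}$ and $Q$ separates $w_{j1}$ from some type, or $a$ is some $b_l$ and $Q$ separates $z$ from some type.

*Proof.* Write $u\to u'$ if the points $u^n$ with $n\ge1$ have an $a$-successor of type $u'$. Call a type *bounded* if its points do not have $\infty$ as an $a$-successor.

We claim that two types separated by $o(Q)$ can be named $u,v$ so that:

* $v$ is bounded;
* for some $u'$ with $u\to u'$, the bracket $Q$ separates $u'$ from every $v'$ with $v\to v'$.

Complementing a bracket exchanges $+$ and $-$, so it suffices to treat $o=a$. Let $Q=(A_p,A'_p)_p$, with $u\in o(Q)^+$ and $v\in o(Q)^-$.

If some $A_p$ were large, every $a(A'_q)$ would contain the large set $a(A_p)$, and $o(Q)^-$ would be empty. So all $A_p$ are small. Similarly, all $A'_p$ are large, since $o(Q)^+\neq\varnothing$.

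Infinitely many points of type $u$ have an $a$-successor in $\bigcup_pA_p\subseteq S$. Points of $S$ have finitely many predecessors, so $u'\in Q^+$ for some $u'$ with $u\to u'$.

Infinitely many points of type $v$ have no $a$-successor in $\bigcap_pA'_p$, a set that contains $\infty$. So $v$ is bounded, and $v'\in Q^-$ whenever $v\to v'$. This proves the claim.

The three assertions now follow from the table. A bounded type must be some $y_i$, with $a=c_{ij}$ for some $j$ or $a=b_l$ for some $l\ne i$. In particular, $w_{ij}$ and $z$ can only play the role of $u$ in the claim. The type $w_{ij}$ has a successor in $S$ only under $c_{ij}$, and $z$ has one only under the $c$-games. ∎

### 4.4 Counting

Call $P$ *regular* if, for all $i,j$, it separates $w_{ij}$ from no type other than $y_i$. Put
$$E(P)=\{(i,j):P\text{ separates }w_{ij}\text{ from some type}\}.$$

**(Row)** If $P$ is regular, all members of $E(P)$ have the same first coordinate.

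To see this, let $(i,j),(i',j')\in E(P)$. Then $w_{ij}$ belongs to $P^+$ or $P^-$, and $P$ separates $w_{i'j'}$ from $y_{i'}$. So $P$ separates $w_{ij}$ from one of these two types. Regularity forces $i=i'$.

Let $t$ be total, and let $\rho$ assign regular brackets to the variables. By Lemma 9(a), $\ell(\rho)$ is regular for every leaf $\ell$. By Lemma 8 and (Poly), $t(\rho)$ is regular too. Define
$$C(t,\rho)=\{j:(i,j)\in E(\ell(\rho))\text{ for some }i\text{ and some }\ell\in L(t)\}.$$

Suppose that $j\in C(t,\rho)$ and $l\notin C(t,\rho)$. By Lemma 9(a), $(j,l)\in E(f(\rho))$ for some leaf argument $f$. By Lemma 8 and (Poly), this pair comes from a leaf or a free variable of $t$. It cannot come from a leaf, because $l\notin C(t,\rho)$. Hence
$$j\in C(t,\rho),\ \ l\notin C(t,\rho)\ \Longrightarrow\ (j,l)\in E(\rho(x))\text{ for some }x\in\mathrm{FV}(t).\tag{5}$$

**Lemma 10.** Let $k>2r$, let $t$ be total and $r$-narrow, and let $\rho$ assign regular brackets. Then $|C(t,\rho)|<k$ and $|C(t,\rho)|\le|\mathrm{FV}(t)|$.

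*Proof.* The first inequality implies the second. Indeed, choose $l\notin C(t,\rho)$ and apply (5). By (Row), each free variable accounts for at most one $j$.

We prove the first inequality by induction on $t$. For variables and constants, $C$ is empty.

If $t$ is $s\vee s'$ or $s\wedge s'$, each operand has at most $r$ free variables. So $|C(t,\rho)|\le2r<k$.

If $t=o(s)$, the new leaf contributes at most one index, by Lemma 9(a). So $|C(t,\rho)|\le r+1<k$.

If $t$ is $\mu x.s$ or $\nu x.s$, then $C(t,\rho)=C(s,\rho')$, where $\rho'$ resets $x$ to the regular bracket $t(\rho)$. The induction hypothesis applies. ∎

### 4.5 Proof of Theorem 7

By induction on terms and duality, it suffices to prove the following. If $s$ is total and $r$-narrow, and the variables other than $x$ have fixed values, then $s$ has a least prefixed point in $x$.

Suppose it has none. By Lemma 8, write $s$ as in (4). Then $f_0$, as a function of $x$, has no least prefixed point either.

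The sets $A_p=f_0^p(\varnothing)$ lie below every prefixed point. They must therefore increase strictly. The prefixed points include $W$ and are closed under finite intersections, so none of them is minimal. Choose a strictly decreasing sequence $A'_p$ of prefixed points.

These two sequences form a bracket $P$. Both are strict and there are finitely many types, so $P^+$ and $P^-$ are nonempty. Thus **$P$ separates some pair of types**.

Let $\rho$ assign $P$ to $x$, and assign to each other variable the constant bracket of its fixed value. From now on, all leaves and their arguments are evaluated at $\rho$.

We have $A_p\subseteq f_0(A_p)$ and $f_0(A'_p)\subseteq A'_p$. So every pair separated by $P$ is separated by $f_0(\rho)$. But $f_0$ is a polynomial in the leaves and the other variables. By (Poly), every pair separated by $P$ is therefore separated by a leaf of $s$.

In particular, $P$ is regular. Using Lemma 8 and (Poly) again, we get:

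**(∗)** Every pair separated by $P$, or by the argument of a leaf, is separated by a leaf.

By Lemma 10, there is some $l\notin C(s,\rho)$. If there were any $j\in C(s,\rho)$, then (5) would give $(j,l)\in E(P)$, and (∗) would give $l\in C(s,\rho)$. So $C(s,\rho)$ is empty. That is, no leaf separates any $w_{ij}$ from anything. It follows in turn that:

1. leaves with operator $c_{ij}$ or $c_{ij}^d$ separate nothing, by Lemma 9(c) and (∗);
2. no leaf separates $z$ from anything, by Lemma 9(b);
3. no leaf separates anything, by Lemma 9(c) and (∗).

By (∗), $P$ separates nothing. This is a contradiction. ∎

## 5. Proofs of Theorems 1 and 3

We first show how to code several monotone operators by one.

**Lemma 11.** Let $\mathbb A=(B;g_1,\dots,g_m)$ be $r$-closed. There are an $r$-closed algebra $(B';G)$ and elements $e,p_1,\dots,p_m\in B'$ with the following property. With the operations
$$g_i'(x)=G((x\wedge e)\vee p_i),$$
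$B'$ is the direct product of $\mathbb A$ and a finite algebra.

*Proof.* Let $B'=B\times\mathcal P(\{1,\dots,m\})$, and put
$$G(A,I)=\Bigl(\bigvee_{i\in I}g_i(A),\ \varnothing\Bigr),\qquad e=(\top,\varnothing),\qquad p_i=(\bot,\{i\}).$$
Then $g_i'(A,I)=(g_i(A),\varnothing)$, as required.

We show by induction that each $r$-narrow term $t$ of $(B';G)$ is total and has the form
$$t(\vec A,\vec I)=\bigl(t_{\vec I}(\vec A),\ t^\circ(\vec I)\bigr).$$
Here $t^\circ$ is monotone, and each $t_{\vec I}$ is an $r$-narrow term of $\mathbb A$ whose free variables are among those of $t$.

Variables, constants and lattice operations are immediate. For $t=G(s)$, take $t^\circ=\varnothing$ and $t_{\vec I}=\bigvee_{i\in s^\circ(\vec I)}g_i(s_{\vec I})$.

For $t=\mu x.s$, let $J$ be the least fixed point of $s^\circ(\cdot,\vec I)$. Take $t^\circ(\vec I)=J$ and $t_{\vec I}=\mu x.s_{J,\vec I}$. This pair is a fixed point of $s$. If $(A,I)$ is any prefixed point, then $J\subseteq I$. Monotonicity of $s$ gives $s_{J,\vec I}(A)\le s_{I,\vec I}(A)\le A$, so our pair is below $(A,I)$.

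The cases of $G^d$ and $\nu$ are dual. ∎

**Proof of Theorem 1.** The formula $\theta_3$ is valid by Proposition 5. The algebra $\mathbb A_3$ is 1-closed by Theorem 7, and its atomic games are normal diamonds. By Lemma 4, Par with the normality axioms for atomic games is sound in $\mathbb A_3$. By Lemma 6, $\theta_3$ fails there.

For the last assertion, replace the twelve atomic games of $\theta_3$ by the games $x\mapsto G((x\wedge e)\vee p_i)$, where $G$ is atomic and $e,p_i$ are proposition letters. The result is valid, being an instance of $\theta_3$. It fails in the 1-closed algebra given by Lemma 11. ∎

**Proof of Theorem 3.**

(1) We use the one-sided sequent calculus, as in [3]. A sequent is a finite set of formulas in negation normal form with no free fixpoint variables, read disjunctively. Write $\overline\Gamma$ for the negation of $\bigvee\Gamma$.

The cut-free system has identity axioms for all formulas, weakening, the usual rules for $\vee$ and $\wedge$, and unfolding rules for $\mu$ and $\nu$. It also has the modal and induction rules
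$$\frac{\Gamma,\ \alpha}{\langle a\rangle\Gamma,\ [a]\alpha},\qquad\qquad
\frac{\Gamma,\ \alpha(\overline\Gamma)}{\Gamma,\ \nu x.\alpha(x)}.$$
We further allow strengthened induction and deep disjunction:
$$\frac{\Gamma,\ \nu x.\alpha(\overline\Gamma\vee x)}{\Gamma,\ \nu x.\alpha(x)},\qquad\qquad
\frac{\Gamma,\ \alpha(\beta),\ \alpha(\beta')}{\Gamma,\ \alpha(\beta\vee\beta')}.$$

In each rule, if the conclusion consists of 1-narrow formulas, so do the premises. This is because inserting closed 1-narrow formulas, or dropping a disjunct, never gives an operand a second free variable. So all formulas in a cut-free proof of $\theta_3$ would be 1-narrow, and would have values in $\mathbb A_3$.

Every rule is sound for these values. The only case that is not immediate is strengthened induction. Let $N=\nu x.\alpha(\overline\Gamma\vee x)$. The premise says $\overline\Gamma\le N$. Hence $N=\alpha(\overline\Gamma\vee N)=\alpha(N)$, and so $\overline\Gamma\le N\le\nu x.\alpha(x)$.

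Since $\theta_3$ fails in $\mathbb A_3$, it has no such proof.

(2) Kozen's system extends polymodal **K** by the prefixed point axiom and Park's induction rule. A proof consisting of $r$-narrow formulas, with or without cut, is sound in every $r$-closed algebra with normal operators. But $\theta_{2r+1}$ fails in the $r$-closed algebra $\mathbb A_{2r+1}$.

(3) The system $\mathbf K_\sharp(\{F\})$ extends polymodal **K** by a constant $\sharp$, the axiom $F(\sharp)\to\sharp$, and the rule that infers $\sharp\to\varphi$ from $F(\varphi)\to\varphi$. It is sound in $\mathbb A_3$ when $\sharp$ is interpreted as $X$. So it does not prove the valid formula $\neg(\sharp\wedge\Psi(\sharp))$. ∎

## 6. Proof of Theorem 2

We use two published results.

**Completeness [9].** Every valid formula of the μ-calculus with one monotone modality is derivable in the Kozen-style calculus. This consists of classical propositional logic with uniform substitution, duality and monotonicity for the modality, the prefixed point axiom, and Park's induction rule.

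**Finite models [12].** Every formula of the modal μ-calculus that is satisfiable in a Kripke model is satisfiable in a finite one.

The second result transfers to monotone modalities by the decomposition used in [6, 13]. Given a model on $W$, form a Kripke model on the disjoint union of $W$ and $\mathcal P(W)$. Put $w\,R_g\,A$ when $w\in g(A)$, and $A\,R_\ni\,w$ when $w\in A$. On $W$, the operator $\langle R_g\rangle[R_\ni]$ acts as $g$. Conversely, these composite operators are monotone in any Kripke model. So every satisfiable formula of the monotone μ-calculus has a finite model.

**Lemma 12.** Let $\varepsilon$ be an unsatisfiable μ-calculus formula with monotone modalities $g_1,\dots,g_m$. There is an $r$ such that $\varepsilon$ has value $\bot$ in every $r$-closed algebra, under every valuation.

*Proof.* Replace each $g_i(\cdot)$ by $G((\cdot\wedge e)\vee p_i)$, with fresh letters $e,p_i$, and treat $g_i^d$ dually. The resulting formula $\varepsilon'$ is unsatisfiable and has one modality. So $\neg\varepsilon'$ has a proof.

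Choose $r$ so that $\varepsilon$ and all formulas in this proof are $r$-narrow. The proof is sound in every $r$-closed algebra. Given an $r$-closed $\mathbb A$, it follows that $\varepsilon'=\bot$ in the algebra of Lemma 11. The first coordinate of this value is the value of $\varepsilon$ in $\mathbb A$. ∎

By conjoining premises, we may write every rule as $\varphi/\chi$, with $\varphi=\top$ for an axiom. A *countermodel* to the rule is a model in which $\varphi$ is true everywhere and $\chi$ is not.

**Lemma 13.** Suppose $\varphi/\chi$ has no finite countermodel. Then there is an $r$ such that $\varphi=\top$ implies $\chi=\top$ in every $r$-closed algebra, under every valuation.

*Proof.* Translate $\varphi$ and $\neg\chi$ into μ-calculus formulas $\alpha$ and $\beta$ in negation normal form, using the clauses in the proof of Lemma 4. Let $q$ be a fresh variable. Define $\delta^q$ recursively by $(o(\delta))^q=o(q\wedge\delta^q)$ for every modality $o=g,g^d$, leaving all other constructs unchanged. Put
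$$Q=\nu q.\alpha^q,\qquad\varepsilon=Q\wedge\beta^q[Q/q].$$

We claim that $\varepsilon$ is unsatisfiable. Otherwise it is true at some point of a finite model. Restrict that model to the nonempty set $Q$, putting $g'(A)=g(A)\cap Q$ for $A\subseteq Q$. By monotonicity, $g^d(A)\cap Q\subseteq(g')^d(A)$ for such $A$.

Interpret $q$ as $Q$. By induction on $\delta$, every point of $Q$ that satisfies $\delta^q$ in the original model satisfies $\delta$ in the restricted model, under the restricted assignment. The modal cases follow from the preceding paragraph. The fixpoint cases follow by comparing approximants, since intersection with $Q$ preserves unions and intersections.

As $Q=\alpha^q[Q/q]$, the restricted model satisfies $\alpha$ everywhere. It also satisfies $\beta$ somewhere. So it is a finite countermodel, and the claim follows.

Take $r$ from Lemma 12. If $\varphi=\top$ in an $r$-closed algebra, then $q=\top$ is a fixed point of $\alpha^q$, so $Q=\top$. Hence $\neg\chi=\beta=\varepsilon=\bot$. ∎

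It remains to handle rules that are only known to preserve validity.

**Lemma 14.** Suppose that every instance of $\varphi/\chi$ with a valid premise has a valid conclusion, and that some instance of $\varphi$ is valid. Then the rule has no finite countermodel.

*Proof.* Suppose $M$ is a finite countermodel. We construct a substitution $\sigma$ such that $\sigma\varphi$ is valid and $\sigma\chi$ is not.

Evaluating a valid instance of $\varphi$ in a one-point model yields a one-point model $O=\{\star\}$ of $\varphi$ itself. In $O$, each atomic game acts as one of the terms $\bot$, $x$, $\top$; call this term $g^O(x)$. Let $M^+$ be the disjoint union of $M$ and $O$, with games acting componentwise. Then $\varphi$ is true everywhere in $M^+$.

For each $v\in M$, take a letter $p_v$ and an atomic game $a_v$. Put $\pi_v=p_v\wedge\bigwedge_{u\ne v}\neg p_u$, and define
$$\kappa=\nu q.\bigwedge_{v\in M}\bigl(a_v(q\wedge\pi_v)\wedge a_v^d(q\wedge\pi_v)\bigr),\qquad
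\kappa_v=\kappa\wedge\pi_v,\qquad
\kappa_\star=\neg\bigvee_{v\in M}\kappa_v.$$
These are game logic formulas, since $\nu q.\gamma(q)=\neg\langle(\gamma^d)^*\rangle\bot$.

Let $\sigma p$ be the disjunction of the $\kappa_v$ over those $v\in M^+$ at which $p$ is true. Let $\sigma g$ be the game
$$x\ \mapsto\ \bigl(\kappa_\star\wedge g^O(x)\bigr)\ \vee\bigvee_{A\subseteq M,\ w\in g^M(A)}\Bigl(\kappa_w\wedge\bigwedge_{v\in A}a_v(x)\Bigr).$$
The constant maps $\bot$ and $\top$ that may occur here are the games $\bot?$ and $(\bot?)^d$.

In any model $N$, the sets $\kappa_v$ for $v\in M^+$ are pairwise disjoint and cover $N$. They define a map $h:N\to M^+$. Unfolding $\kappa$ gives $\kappa\subseteq a_v(\kappa_v)\cap a_v^d(\kappa_v)$ for $v\in M$. So, by monotonicity and (D), for every $D\subseteq M^+$ a point of $\kappa$ belongs to $a_v(h^{-1}D)$ exactly when $v\in D$. It follows that
$$(\sigma g)(h^{-1}D)=h^{-1}\bigl(g^{M^+}(D)\bigr).$$

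By simultaneous induction, this identity extends to all games, and the value of each formula $\sigma\delta$ in $N$ is the preimage of the value of $\delta$ in $M^+$. For iteration, the approximants in $M^+$ stabilize after finitely many steps, and their preimages are the approximants in $N$. Thus $\sigma\varphi$ is valid.

Now let $N$ have the same points as $M$. Make $p_v$ true only at $v$, and let $a_v(A)$ be all of $N$ if $v\in A$, and empty otherwise. Then $\kappa$ is true everywhere, and $h$ is the inclusion of $M$ in $M^+$. So $\sigma\chi$ is false somewhere in $N$. This contradicts the hypothesis. ∎

**Proof of Theorem 2.** Suppose a finite set of rules derives exactly the valid formulas. Then every instance of every rule preserves validity, because valid premises are derivable. Discard the rules that have no instance with all premises valid, since these are never used.

By Lemmas 14 and 13, there is a single $r$ such that each remaining rule $\varphi/\chi$ preserves the value $\top$ in all $r$-closed algebras. Put $k=2r+1$, and fix a valuation in $\mathbb A_k$.

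Consider any instance $\sigma\varphi/\sigma\chi$, where the rule has atomic games $g_1,\dots,g_m$. By Theorem 7 and Lemma 4(b), the algebra $(B_k;\sigma g_1,\dots,\sigma g_m)$ is $r$-closed. Under the valuation $p\mapsto\sigma p$, the values of $\varphi$ and $\chi$ in this algebra are the values of $\sigma\varphi$ and $\sigma\chi$ in $\mathbb A_k$. So the instance preserves the value $\top$ in $\mathbb A_k$.

Hence every derivable formula has value $\top$ in $\mathbb A_k$. By Lemma 6, $\theta_k$ is not derivable. By Proposition 5 it is valid, a contradiction. ∎
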